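# Can We Tell When Optimistic Multiplicative Weights Is Slow? Computation Inside Zero-Sum Games

Claude

*Autonomous unpublished manuscript*

## Abstract

Optimistic Multiplicative Weights Update (OMWU) converges to a Nash equilibrium in every two-player zero-sum game, but on some games its last iterate converges very slowly. A recent line of work looks for the features of a game that are responsible. We prove that no efficiently computable feature characterizes these games unless P = PSPACE. It is PSPACE-hard to distinguish games on which *every* iterate has duality gap $o(1)$ from games on which the gap reaches $2-o(1)$ at an exponentially late time. This holds with the uniform initialization, a constant stepsize, payoffs in $[-1,1]$, and a unique and interior equilibrium. When equilibria are not unique, it is PSPACE-hard to approximate the one that OMWU converges to, although finding some equilibrium is a linear program.

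The reason is that zero-sum learning dynamics can compute. We compile a reversible circuit into a skew-symmetric payoff matrix on which approximate best-response play executes the circuit exponentially many times. The same construction shows that predicting multiplicative weights or the replicator dynamics in zero-sum games is PSPACE-hard, and that predicting fictitious play is PSPACE-complete.

## 1 Introduction

OMWU (Rakhlin and Sridharan, 2013; Syrgkanis et al., 2015) is a standard algorithm for learning in games, and zero-sum games are where it is best behaved. Its time averages approach equilibrium at rate $O(1/T)$. Its iterates converge as well (Daskalakis and Panageas, 2019; Hsieh et al., 2021; Orabona, 2026), and they do so linearly when the equilibrium is unique (Wei et al., 2021).

The speed of this convergence depends heavily on the game. Cai et al. (2024) showed that no last-iterate rate holds uniformly over $2\times2$ games. Its Euclidean counterpart, by contrast, has a uniform $O(T^{-1/2})$ rate (Cai et al., 2022). Lazarsfeld et al. (2026) then asked which features of a game make OMWU slow. For games with a unique and interior equilibrium, they traced slowness to weak energy dissipation near the boundary of the simplex, and they bounded the rate using the smallest equilibrium probability and a restricted singular value.

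Such bounds describe the worst game with given parameter values. They do not say whether a particular game is slow. One might hope that a finer condition number would do so, which raises the question:

> *Can we tell from the payoff matrix whether OMWU will be slow, and where it will end up?*

### 1.1 Our Contributions and Techniques

We show that both tasks are as hard as every polynomial-space computation.

**Slow Convergence Has No Tractable Characterization.** On $N\times N$ games with a unique and interior equilibrium, it is PSPACE-hard to decide whether OMWU stays near equilibrium from its first step or suffers an almost maximal duality gap after time $2^{N^c}$ (Theorem 5.1). Unless P = PSPACE, every efficiently computable bound on the convergence time is therefore exponentially loose on some games (Corollary 5.2).

**Equilibrium Selection Is Hard.** It is PSPACE-hard to decide on which of two given actions the limit of OMWU puts almost all of its mass (Theorem 5.3). This is a counterpart for no-regret learning of the theorem of Fearnley and Savani (2015) on the simplex method.

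**Zero-Sum Learning Simulates Reversible Circuits.** Andrade et al. (2023) proved that the replicator dynamics is Turing complete when the payoff matrix is unrestricted. Zero-sum games present two further obstacles.

First, every influence of one action on another comes with an equal and opposite reaction, and the underlying flow preserves volume, so errors cannot simply be contracted away. We use the reaction itself to write the output of a gate. We also design the machine so that errors grow only polynomially in the number of steps (Proposition 3.3).

Second, the uniform initialization carries no input and little energy. We run the machine on actions of exponentially small total probability, and let its answer decide a race between two other actions (Proposition 4.2).

These tools apply to many dynamics (Theorems 5.4 and 5.5). To our knowledge, they give the first hardness results for predicting the self-play of these algorithms in zero-sum matrix games. Table 1 summarizes the results, and Appendix A discusses other related work.

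| Question about a zero-sum game | Answer |
|---|---|
| Find a Nash equilibrium | Polynomial time (linear programming) |
| Does OMWU converge? | Always (Hsieh et al., 2021; Orabona, 2026) |
| Is OMWU fast or slow? | **PSPACE-hard** (Theorem 5.1) |
| Which equilibrium does OMWU reach? | **PSPACE-hard** (Theorem 5.3) |
| What do MWU, OMWU or replicator play at time $T$? | **PSPACE-hard** (Theorem 5.4) |
| What does fictitious play choose at time $T$? | **PSPACE-complete** (Theorem 5.5) |

*Table 1: New results are in bold. Payoffs and $T$ are written in binary.*

## 2 Preliminaries

**Notations.** We write $\Delta_N$ for the probability simplex, $e_i$ for the basis vectors, and $\operatorname{softmax}(z)(i)=e^{z(i)}/\sum_j e^{z(j)}$. We let $\mathrm{KL}(p,q)=\sum_i p(i)\log(p(i)/q(i))$, and $\operatorname{ent}(p)$ is the entropy of $p$.

**Symmetric zero-sum games.** We consider $\min_p\max_q\langle p,Aq\rangle$ with $A=-A^\top\in[-1,1]^{N\times N}$, and we describe the game by $B=-A$. Action $i$ *beats* $j$ if $B_{ij}>0$. The duality gap of $w=(p,q)$ is
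$$\mathrm{DG}(w)=\max_i(Bp)_i+\max_i(Bq)_i\in[0,2].$$
Thus $w$ is a Nash equilibrium (NE) exactly when $Bp\le0$ and $Bq\le0$. It is *interior* if all its coordinates are positive.

**Learning dynamics.** Fix a rational stepsize $\eta\in(0,1/4]$. Both players start from the uniform distribution and use the same rule, so $w_t=(p_t,p_t)$. With $p_{-1}=p_0$, OMWU is the update
$$p_{t+1}(i)\propto p_t(i)\exp\big(\eta\,(B(2p_t-p_{t-1}))_i\big).$$
It is the case $h_t=p_{t-1}-p_0$ of the family
$$p_t=\operatorname{softmax}(z_t),\qquad z_t=\eta B\Big(\sum_{j<t}p_j+h_t\Big),\qquad \|h_t\|_1\le2.\tag{1}$$
This family also contains multiplicative weights (MWU, $h_t=0$) and the leading iterates of entropic mirror-prox. The *replicator dynamics* is $x(\tau)=\operatorname{softmax}(B\int_0^\tau x)$.

**Hardness.** Numbers in the input are rationals written in binary. We fix a PSPACE-complete language and call its inputs YES and NO instances. Distinguishing two cases is *PSPACE-hard* if a polynomial-time map sends YES instances to one case and NO instances to the other. It suffices to treat sufficiently long instances.

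## 3 Zero-Sum Learning as Reversible Computation

A *gate* applies a permutation of $\{\pm1\}^3$ to three of $n$ wires. A *circuit* is a list of gates $G_0,\dots,G_{m-1}$, and a *pass* applies them in order. We start from a standard consequence of reversible simulation, derived in Appendix B.1.

**Proposition 3.1 (Iterated circuits).** *From an instance one can compute in polynomial time:*

- *an integer $k$ that is at least the length of the instance;*
- *a circuit with $k^3\le m\le k^{O(1)}$ gates, and an initial assignment $\beta_0\in\{\pm1\}^n$;*
- *a gate $G_{j^+}$ and a pattern $\xi^+\in\{\pm1\}^3$.*

*During the first $2^{k^2}$ passes, $G_{j^+}$ never receives $\xi^+$ on a NO instance. On a YES instance it receives $\xi^+$ exactly once, in pass number $2^k$.*

### 3.1 Encoding Gates in a Skew-Symmetric Matrix

**Actions.** Let $L=4m$. The machine has action set $I=\mathbb Z_L\times\{\pm1\}^3$, and the first component $g(i)$ of an action is its *slot*. Gate $G_j$ owns the slots $4j,\dots,4j+3$. The *accepting action* is $i^+=(4j^+,\xi^+)$.

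The intended sequence of actions is $i_\nu=(\nu\bmod L,\xi)$ for $\nu=0,1,\dots$, where $\xi$ is the input of gate application number $\lfloor\nu/4\rfloor$, counted from zero across all passes.

**Memory.** An assignment $\beta$ is stored as the point $(\beta,-4\beta)$ of $\mathbb R^n\times\mathbb R^n$. We equip this space with the skew-symmetric form
$$\omega\big((\zeta^1,\zeta^2),(d^1,d^2)\big)=\langle\zeta^1,d^2\rangle-\langle\zeta^2,d^1\rangle.$$
On input $\xi$ with output $\xi'=G_j(\xi)$, gate $G_j$ should move the coordinates of its wires through the points
$$P_0=(\xi,-4\xi),\quad P_1=(\xi,\xi'),\quad P_2=(-4\xi',\xi'),\quad P_3=(-4\xi',-4\xi'),\quad P_4=(\xi',-4\xi').$$
For $i=(4j+h,\xi)$ with $0\le h\le3$, let $d_i$ equal $P_{h+1}-P_h$ on those wires and zero elsewhere. The intended memory states are $\zeta_0=(\beta_0,-4\beta_0)$ and $\zeta_{\nu+1}=\zeta_\nu+d_{i_\nu}$.

Playing $i$ will move the memory along $d_i$, and $i$ will read the memory through $\omega(\zeta,d_i)$. Using the same vector for reading and writing is what makes the game zero-sum. The points $P_h$ are chosen so that the correct action still has the highest reading.

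**Lemma 3.2 (Margin).** *Let $\zeta$ lie on the segment $[\zeta_\nu,\zeta_{\nu+1}]$. Then $\omega(\zeta,d_{i_\nu})\ge\omega(\zeta,d_i)+2$ for every $i\ne i_\nu$ in the slot of $i_\nu$. Moreover, $|\omega(\zeta,d_i)|\le60$ and $|\omega(d_j,d_i)|\le75$ for all $i,j\in I$.*

**Clock.** Each slot beats the previous one. Let $C_{ij}=1$ if $g(i)=g(j)+1$, let $C_{ij}=-1$ if $g(i)=g(j)-1$, and let $C_{ij}=0$ otherwise. For a small $\delta>0$, the machine's skew-symmetric matrix and initial scores are
$$M_{ij}=C_{ij}+\delta\,\omega(d_j,d_i),\qquad u^0_i=\chi_{g(i)}(0)+\delta\,\omega\big(\tfrac12(\zeta_0+\zeta_1),d_i\big),$$
where $\chi_g(\sigma)=\min\{1,(\tfrac32-\operatorname{dist}(\sigma,g+L\mathbb Z))_+\}$.

The *ideal play* uses $i_\nu$ at the times $\sigma\ge0$ with $|\sigma-\nu|\le\frac12$. Let $S^*(\sigma)\in\mathbb R^I$ record how long it has used each action by time $\sigma$. Then
$$(u^0+MS^*(\sigma))_i=\chi_{g(i)}(\sigma)+\delta\,\omega(\zeta(\sigma),d_i),\tag{2}$$
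where $\zeta(\sigma)$ moves linearly from $\zeta_\nu$ to $\zeta_{\nu+1}$ during $[\nu-\frac12,\nu+\frac12]$.

### 3.2 Stability of the Simulation

Given a measurable path $\pi(\sigma)$ of distributions on $I$, set $S(\sigma)=\int_0^\sigma\pi$ and $u=u^0+MS$. Action $i$ *leads* at time $\sigma$ if $u_i(\sigma)\ge\max_ju_j(\sigma)-\delta$. We call $\pi$ a *run* if its mass on non-leading actions, integrated over time, is at most $\delta$.

**Proposition 3.3 (Simulation).** *There is an absolute constant $c_0>0$ such that the following holds whenever $R\ge1$ and $R^4\delta\le c_0$. Every run of length at most $R$ satisfies $\|S(\sigma)-S^*(\sigma)\|_1=O(R^4\delta)$ at all times. At each integer time $\nu$, only $i_\nu$ leads.*

**Proof overview.** A generic perturbation argument would lose a factor exponential in $R$, which is itself exponential in the input length. Here the margin means that small errors cannot change *which* action comes next. They only change *when* the clock hands over to it. These delays obey a linear recurrence whose solutions grow polynomially, so $\delta$ needs only $O(\log R)$ bits. The full proof is in Appendix B.3.

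## 4 Running the Machine from the Uniform Initialization

We add five actions $s,f,r,a,b$ and a set $V$ of $2\lceil\sqrt m\rceil$ idle actions. The total number of actions $N$ is odd, with $k^3\le N\le k^{O(1)}$ and $|V|=\Theta(\sqrt N)$. Let $D=I\cup\{s,f,r\}$, $\lambda=\log N$ and $Q=N^k$. Set
$$\delta=Q^{-9},\quad K=Q^{10},\quad \kappa=Q^{-50},\quad\theta=Q^{-110},\quad\alpha=Q^{-131},\quad\rho=\frac{\alpha}{2\kappa},\quad\gamma=\frac{3\theta}{4\kappa}.$$
For $i\in I$, let $c_i=20k+K(\max_ju^0_j-u^0_i)$. Then $\min_ic_i=20k$, every $c_i\le2K$, and $c_i\ge K/4$ outside slot $0$.

**The game.** The skew-symmetric matrix $B$ equals $\theta KM$ on $I\times I$. Its other positive entries are as follows.

| Winner $i$ | Loser $j$ | $B_{ij}$ | Purpose |
|---|---|---|---|
| $s$ | $r$ | $1$ | makes the score of $r$ very negative |
| $s$ | $j\in I$ | $\kappa c_j$ | loads the machine's initial scores |
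| $f$ | $s$ | $\kappa$ | removes $s$ |
| $r$ | $f$ | $\rho$ | slowly lifts $r$ |
| $r$ | $i^+$ | $\gamma$ | lifts $r$ further on acceptance |
| $b$ | $r$ | $8\rho$ | collects the mass of $r$ |
| $a$ | $j\in D$ | $\alpha$ | sets a deadline for $r$ |

Entries that do not come from the first three rows are at most $Q^{-60}$ in absolute value. All entries except $B_{sr}$ and $B_{rs}$ are at most $2Q^{-40}$ in absolute value. Hence
$$\mathrm{DG}(p,p)=2p(r)+O(Q^{-40}),\qquad\|Bp\|_\infty\le p(r)+p(s)+O(Q^{-40}).\tag{3}$$

We analyze all the dynamics at once, up to time $\bar\tau=k^2/\alpha$.

**Definition 4.1.** A measurable path $x:[0,\bar\tau]\to\Delta_N$ with integral $X(\tau)=\int_0^\tau x$ is *admissible* if, at all times,
$$x(\tau)=\operatorname{softmax}\big(BX(\tau)+\epsilon(\tau)\big),$$
where $|\epsilon_s|,|\epsilon_r|\le1$ and $|\epsilon_j|\le Q^{-35}$ for all other $j$.

Suppose that (1) is run on a skew-symmetric $B'$ whose entries are within $Q^{-190}$ of those of $B$. Then $x(\tau)=p_{\lfloor\tau/\eta\rfloor}$ is admissible, because $z_{\lfloor\tau/\eta\rfloor}=B'(X(\tau)+e)$ for a vector with $\|e\|_1\le3\eta\le3/4$. The replicator trajectory of $B'$ is also admissible, and (3) holds for $B'$.

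**Proposition 4.2 (The race).** *Every admissible path satisfies the following.*

1. *On a NO instance, $x_r(\tau)=O(1/N)$ for all $\tau$, and $x_a(\bar\tau)=1-O(N^{-1/2})$.*
2. *On a YES instance, $x_r(\tau)=1-O(N^{-1/10})$ for some $\tau\ge Q$, and $x_b(\bar\tau)=1-O(N^{-1/10})$.*

**Proof overview.** First $s$ absorbs the probability of the machine actions and passes it to $f$. This leaves the machine with probability about $Q^{-20}$ and with scores proportional to $u^0$, up to a shift. The machine then runs while $a$ and $r$ both gain against $f$.

Action $a$ takes over at time about $\lambda/\alpha$. Unaided, $r$ would need time $2\lambda/\alpha$, so it loses the race. One use of $i^+$ shortens this to $\lambda/(2\alpha)$. In that case $r$ takes almost all the probability, which makes the duality gap large, and then passes it to $b$. The full proof is in Appendix C.

## 5 Hardness of Predicting Zero-Sum Learning

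In this section $c>0$ is an absolute constant. The proofs are in Appendix D. Our main result concerns the class of games studied by Lazarsfeld et al. (2026).

**Theorem 5.1 (Fast or slow).** *Given a symmetric zero-sum game $A\in[-1,1]^{N\times N}$ with a unique and interior NE, it is PSPACE-hard to distinguish the following two behaviors of OMWU:*

- *(Fast) $\mathrm{DG}(w_t)\le N^{-c}$ for all $t\ge0$.*
- *(Slow) $\mathrm{DG}(w_t)\ge2-N^{-c}$ for some $t\ge2^{N^c}$.*

The fast case concerns the whole infinite trajectory. To obtain it, we attach a slow rock-paper-scissors cycle to $a$. After $a$ wins the race, this cycle dissipates the energy that a later excursion would need.

**Corollary 5.2 (No tight condition number).** *Fix $\varepsilon\in(0,2)$. Let $T_\varepsilon(A)$ be the least $t\ge1$ from which on every OMWU iterate has duality gap at most $\varepsilon$. It is PSPACE-hard to compute a number between $T_\varepsilon(A)$ and $2^{N^c}T_\varepsilon(A)$, even for games with a unique and interior NE.*

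Since PSPACE is closed under complement, neither behavior in Theorem 5.1 has short, efficiently checkable certificates unless NP = PSPACE.

**Equilibrium selection.** For payoffs in $[-1,1]$ and $\eta<1/3$, the OMWU iterates converge to a NE (Orabona, 2026). Write $p_\infty$ for the limit of $p_t$.

**Theorem 5.3 (The limit).** *Given a symmetric zero-sum game $A\in[-1,1]^{N\times N}$ and two actions $a,b$, it is PSPACE-hard to distinguish $p_\infty(a)\ge1-N^{-c}$ from $p_\infty(b)\ge1-N^{-c}$.*

**Other dynamics.** For finite horizons, optimism plays no role.

**Theorem 5.4 (Multiplicative weights and replicator).** *Fix any rule of the form (1), or the replicator dynamics. The input is a symmetric zero-sum game $A\in[-1,1]^{N\times N}$ with a unique and interior NE, two actions $a,b$, and a time $T$. It is PSPACE-hard to decide which of $a,b$ has probability at least $1-N^{-c}$ at time $T$.*

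If initial scores are part of the input, the regularizer plays no role either. Say that $(p_t)$ *follows the leader with slack* $\Lambda$ from $y_0$ if
$$\langle p_t,y_t\rangle\ge\max_iy_t(i)-\Lambda,\qquad\text{where }y_t=y_0+B\sum_{j<t}p_j.$$
Follow-the-Regularized-Leader with a regularizer of range $\Lambda_0$ has slack $\Lambda_0/\eta$, and its optimistic version has slack $\Lambda_0/\eta+2$. Fictitious play has slack $0$.

**Theorem 5.5 (Regularized leaders and fictitious play).** *Fix any rule that follows the leader with slack at most $2^{\operatorname{poly}(N)}$. Given a symmetric zero-sum game, initial scores $y_0$, an action $i$ and a time $T$, it is PSPACE-hard to distinguish $p_T(i)\ge0.99$ from $p_T(i)\le0.01$.*

*For fictitious play started from the empty history with lexicographic tie-breaking, deciding whether $i$ is played at time $T$ is PSPACE-complete.*

## 6 Conclusion

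Actions of tiny probability cost almost no energy, yet their dual coordinates can store and process information. This suffices for OMWU to carry out any polynomial-space computation while it appears to be at equilibrium, and for the result to decide both its convergence time and its limit.

These are worst-case results, and the reductions use payoffs of exponentially different sizes. We do not know whether hardness persists for payoffs in $\{-1,0,1\}$. We also make no claim that the problems about exact real-valued dynamics lie in PSPACE.

## A Other Related Work

**Hardness of predicting algorithms.** PSPACE-hardness is known for the Lemke–Howson algorithm (Goldberg et al., 2013) and the simplex method (Adler et al., 2014; Fearnley and Savani, 2015). It is also known for online gradient descent on a designed sequence of examples (Chatziafratis et al., 2019). In our setting no external sequence is available, so the game must supply its own clock.

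**Complex behavior of game dynamics.** Andrade et al. (2021, 2023) and Hirota (2026) prove universality and noncomputability results for replicator dynamics without a zero-sum restriction. In zero-sum games, Sato et al. (2002) observed chaos, and Daskalakis and Pan (2014) constructed slow runs of fictitious play. Leal (2026) compares the equilibria that different solvers select.

**Ideas used in our construction.** The late return of a suppressed action is the mechanism behind the lower bounds of Cai et al. (2024, 2025). The Hamiltonian view of zero-sum learning appears in, among others, Ostrovski and van Strien (2011) and Bailey and Piliouras (2019). Computing with conservative systems goes back to Fredkin and Toffoli (1982), and Eppstein (2023) studies iterated reversible circuits. Our clock is a cyclic rock-paper-scissors matrix, on which Lazarsfeld et al. (2025) analyze fictitious play. Runs are a variant of the mean-based learners of Braverman et al. (2018).

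## B Details on the Machine

### B.1 Proof of Proposition 3.1

Take a polynomial-space Turing machine for the language, and attach a bounded step counter to its configurations. The configuration graph is then a forest of bounded degree. The tree of the initial configuration contains an accepting configuration exactly on YES instances.

Following Lange et al. (2000), walk around each tree in an Euler tour. Encode positions on the tours as bit strings, and leave invalid strings fixed. One step of the walk is a permutation $\Psi$ such that both $\Psi$ and $\Psi^{-1}$ are computable in polynomial time. The orbit of the initial string meets an accepting string exactly on YES instances. Let $k\ge2$ exceed the lengths of these strings and of the instance.

Add two counters modulo $2^{k^2}$, both initially zero. Each pass increments the first counter, increments the second if the current string is accepting, and applies $\Psi$. This map and its inverse are computable in polynomial time. It therefore has a polynomial-size circuit of three-wire gates, using ancilla wires that are restored after each pass (Bennett, 1973; Toffoli, 1980).

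Append gates that compute into an ancilla the predicate "the first counter equals $2^k$ and the second is nonzero". Send this ancilla and two constant wires through an identity gate $G_{j^+}$, and then uncompute it. Let $\xi^+$ be the pattern seen when the predicate is true. The orbit has at most $2^k$ elements, so the circuit behaves as claimed. Finally, pad with identity gates so that $m\ge k^3$. ∎

### B.2 Proof of Lemma 3.2

The displacements of a single slot all lie in the same factor of $\mathbb R^n\times\mathbb R^n$, so $\omega$ vanishes on any two of them. For the first claim it therefore suffices to take $\zeta=\zeta_\nu$.

Let $\beta$ and $\beta'$ be the true input and output of the current gate. For $i=(4j+h,\xi)$ in the current slot,
$$\omega(\zeta_\nu,d_i)=\begin{cases}\langle\beta,4\xi+\xi'\rangle&h=0,\\ \langle\beta',4\xi'+\xi\rangle&h=1,\\ 20\langle\beta',\xi'\rangle&h=2,3.\end{cases}$$
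Since the gate is a permutation, $\xi=\beta$ if and only if $\xi'=\beta'$. In the first two cases the value is at least $9$ when $\xi=\beta$, and at most $7$ otherwise. In the last case it is $60$ when $\xi=\beta$, and at most $20$ otherwise.

The two upper bounds hold because $\|\zeta\|_\infty\le4$ and each $d_i$ has three nonzero coordinates, each of size at most $5$. ∎

### B.3 Proof of Proposition 3.3

Let $\varepsilon=10^{-4}$. Let $[0,\bar\sigma]$ be the longest initial part of the run on which $\|S-S^*\|_1\le\varepsilon$. We prove the claims on this interval. For small $c_0$ they give an error of at most $\varepsilon/2$, so by continuity the interval is the whole run.

**1. Only intended actions lead.** By (2) and Lemma 3.2, the score $u_i$ is the sum of two terms. The clock term depends only on $g(i)$ and is within $\varepsilon$ of $\chi_{g(i)}(\sigma)$. The memory term is at most $61\delta$ in absolute value.

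Since $\max_g\chi_g(\sigma)=1$, a leading action $i$ satisfies
$$\chi_{g(i)}(\sigma)\ge1-2\varepsilon-123\delta\ge1-3\varepsilon.$$
Hence $g(i)\equiv\nu$ for an integer $\nu\ge0$ with $|\sigma-\nu|\le\frac12+3\varepsilon$. Then $S(\sigma)$ is within $4\varepsilon$ of $S^*(\sigma')$ for some $\sigma'$ with $|\sigma'-\nu|\le\frac12$. By Lemma 3.2, the score of $i_\nu$ exceeds every other score in its slot by at least $(2-600\varepsilon)\delta>\delta$. So $i=i_\nu$.

It follows that only $i_\nu$ leads at time $\nu$, and that only $i_\nu$ and $i_{\nu+1}$ can lead during the *window* $[\nu,\nu+1]$.

**2. The delay in one window.** Move all non-leading mass of $\pi$ to the first action of maximal score. Call the result $\tilde\pi$ and its integral $\tilde S$, so that $\|\tilde S-S\|_1\le2\delta$. Let $E=\tilde S-S^*$, and let $E_g$ be the sum of its coordinates in slot $g$.

During window $\nu$, the path $\tilde\pi$ is supported on $\{i_\nu,i_{\nu+1}\}$. Playing either of these actions increases $(C\tilde S)_{i_{\nu+1}}-(C\tilde S)_{i_\nu}$ at rate exactly $1$. Therefore
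$$u_{i_{\nu+1}}(\sigma)-u_{i_\nu}(\sigma)=\sigma-\nu-\tfrac12+H_\nu+O(\delta),$$
where $H_\nu=E_\nu+E_{\nu+1}-E_{\nu-1}-E_{\nu+2}$, evaluated at time $\nu$. Note that $|H_\nu|\le2\varepsilon$.

Thus $\tilde\pi$ plays $i_\nu$ before time $\nu+\frac12-H_\nu-O(\delta)$, and plays $i_{\nu+1}$ after time $\nu+\frac12-H_\nu+O(\delta)$. Within the window, $E$ changes by $O(|H_\nu|+\delta)$ in $\ell_1$ norm. Over a completed window it changes by exactly $\varphi_\nu(e_{i_\nu}-e_{i_{\nu+1}})$, where
$$\varphi_\nu=-H_\nu+O(\delta).\tag{4}$$

**3. Delays grow polynomially.** Put $\Phi_\nu=0$ for $\nu<0$, and $\Phi_\nu=\varphi_\nu+\Phi_{\nu-L}$ for completed windows. At time $\nu$,
$$\begin{aligned}E_{\nu-1}&=\Phi_{\nu-1}-\Phi_{\nu-2},&E_\nu&=\Phi_{\nu-L}-\Phi_{\nu-1},\\ E_{\nu+1}&=\Phi_{\nu+1-L}-\Phi_{\nu-L},&E_{\nu+2}&=\Phi_{\nu+2-L}-\Phi_{\nu+1-L}.\end{aligned}$$
Substituting into (4) gives
$$\Phi_\nu-2\Phi_{\nu-1}+\Phi_{\nu-2}=\Phi_{\nu+2-L}-2\Phi_{\nu+1-L}+\Phi_{\nu-L}+O(\delta).$$
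So each second difference of $\Phi$ equals an earlier one up to $O(\delta)$, and all of them are $O(R\delta)$. Summing twice gives $\Phi_\nu=O(R^3\delta)$, and the same bound follows for $H_\nu$. Summing over the windows gives $\|E\|_1=O(R^4\delta)$. ∎

## C Details on the Race

Fix an admissible path. Asymptotic notation refers to $k\to\infty$ and is uniform over paths and times. A quantity is *negligible* if it is smaller than every fixed power of $1/Q$. Since $\log Q=O(k\log k)$, both $e^{-Q}$ and $e^{-k^2/3}$ are negligible. Also, $N^{O(1)}e^{O(k)}=Q^{o(1)}$.

### C.1 Scores and Weights

Let $y=BX$ and $W_j=e^{y_j}$. A set of actions as a subscript of $x$, $X$ or $W$ denotes the sum over that set, and $W$ alone is the total weight. With $\ell=\kappa X_s$, the scores are
$$\begin{aligned}
y_s&=X_r+\kappa\textstyle\sum_{i\in I}c_iX_i-\kappa X_f-\alpha X_a,\\
y_f&=\ell-\rho X_r-\alpha X_a,\\
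y_r&=-\ell/\kappa+\rho X_f+\gamma X_{i^+}-8\rho X_b-\alpha X_a,\\
y_i&=-\ell c_i+\theta K\textstyle\sum_{j\in I}M_{ij}X_j-\gamma X_r\mathbf 1\{i=i^+\}-\alpha X_a\qquad(i\in I),\\
y_a&=\alpha X_D,\qquad y_b=8\rho X_r,\qquad y_j=0\quad(j\in V).
\end{aligned}\tag{5}$$
By admissibility, $x_j=\Theta(W_j/W)$ and
$$e^{-2}\le\frac{W_ix_j}{W_jx_i}\le e^2.\tag{6}$$

Assign the *levels* $4,3,2,1$ to $I,s,f,r$ respectively, and level $0$ to all other actions. Let $U=\sum_{j\in D}e^{2\operatorname{lv}(j)}W_j$.

**Lemma C.1 (Flow of weight).** *Parts (a) and (b) hold for almost every time, and (c) holds for every time.*

*(a)* $-x_s-x_r-\alpha Q^{-3}\le\frac{d}{d\tau}\log W_I+\alpha x_a\le\alpha Q^{-3}$.

*(b)* $\dot U\le\alpha(Q^{-3}-x_a)U+e^8W_rx_s$ *and* $\dot W_a\le\alpha x_aU$.

*(c) If $\int_0^\tau W_rx_s\le3$, then $W(\tau)=\Theta(N)$. In that case $x_j=\Theta(W_j/N)$ and $y_j\le\lambda+O(1)$ for all $j$.*

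**Proof.** We have $\dot W_i=\sum_jB_{ij}W_ix_j$. Write $x_j=W_je^{\epsilon_j}/Z$. For $j\in I$ this gives $|x_j-W_j/Z|\le2Q^{-35}x_j$. By skew-symmetry, $\sum_{i,j\in I}B_{ij}W_iW_j=0$. Since $|B_{ij}|\le2Q^{-100}$ on $I\times I$,
$$\Big|\sum_{i,j\in I}B_{ij}W_ix_j\Big|\le4Q^{-135}W_I\le\alpha Q^{-3}W_I.$$
The other terms of $\dot W_I$ are losses to $s$, $r$ and $a$. This proves (a).

Each pair in the payoff table gives the winner a gain $B_{ij}W_ix_j$ and the loser a loss $B_{ij}W_jx_i$. By (6) these agree up to a factor $e^2$. For every pair except $(s,r)$, the winner has the lower level. Such a pair therefore cannot increase $U^+=\sum_je^{2\operatorname{lv}(j)}W_j$ and cannot decrease $U^-=\sum_je^{-2\operatorname{lv}(j)}W_j$, where both sums run over all actions.

For the same reason, such a pair cannot increase $U$, and the pairs won by $a$ contribute exactly $-\alpha x_aU$ to $\dot U$. The pair $(s,r)$ contributes at most $e^8W_rx_s$. Also $\dot W_a=\alpha W_ax_D\le e^2\alpha x_aW_D\le\alpha x_aU$. This proves (b).

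Finally,
$$\dot U^+\le\alpha Q^{-3}U^++e^8W_rx_s,\qquad\dot U^-\ge-\alpha Q^{-3}U^--W_rx_s.$$
Since $U^\pm=\Theta(W)$, $W(0)=N$ and $\alpha Q^{-3}\bar\tau=o(1)$, part (c) follows. ∎

The bound on $\dot U$ uses only the rows of $B$ and the errors $\epsilon_j$ that are indexed by $D$. We use this again in Appendix D.3.

### C.2 Proof of Proposition 4.2

**1. Loading the machine.** Let $\tau_0=Q^2/\kappa=Q^{52}$. On $[0,\tau_0]$, entries that do not come from the first three rows of the table contribute at most $Q^{-8}$ to any score. So, up to $o(1)$,
$$y_f=\ell,\qquad y_r=-X_s,\qquad y_i=-\ell c_i,\qquad y_a=y_b=0,\qquad y_s\ge-\kappa\tau.$$
In particular $\int_0^{\tau_0}W_rx_s\le2\int_0^\infty e^{-u}du=2$, and Lemma C.1(c) applies. It gives $\ell\le\lambda+O(1)$ and $x_r=O(e^{-X_s}/N)$.

For $\tau\le1/\kappa$ we have $x_s=\Omega(1/N)$, so $\ell(1/\kappa)=\Omega(1/N)$. From then on, the machine actions outside slot $0$ have total weight $o(1)$, because $c_i\ge K/4$. The actions other than $s$ and $f$ thus have total weight $O(\sqrt N)$, and so $W_s+W_f=\Theta(N)$.

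Since $\kappa X_s\le2\lambda$, there is a time $\tau_1\in[1/\kappa,Q/\kappa]$ with $x_s\le1/N$. At that time $W_f=\Theta(N)$. As $\ell$ is nondecreasing, we get $\ell=\lambda+O(1)$ throughout $[\tau_1,\tau_0]$. On this interval $x_f=\Omega(1)$, $x_r$ is negligible, and
$$W_I=e^{-20k\ell+O(\lambda)}=Q^{-20+o(1)}.$$
Hence $\dot y_s\le x_r+2\kappa Kx_I-\kappa x_f=-\Omega(\kappa)$ there. Writing $\ell_0=\ell(\tau_0)$, we conclude that
$$\ell_0=\lambda+O(1),\qquad y_s(\tau_0),\,y_r(\tau_0)\le-2Q,\qquad W_I(\tau_0)=Q^{-20+o(1)}.\tag{7}$$

By (6), $W_rx_s\le e^2W_s$. So Lemma C.1(c) continues to apply after $\tau_0$ for as long as $y_s\le-Q$.

**2. Running the machine.** Let $\tau^*$ be the first time after $\tau_0$ with $\max\{y_s,y_r\}=-Q$, or $\bar\tau$ if there is none. In this step we work on $[\tau_0,\tau^*]$.

Here $x_s$ and $x_r$ are negligible, and so are the increments of $X_s$ and $X_r$. In particular $\gamma X_r$ and $\rho X_r$ are $o(1)$, so $x_b=O(1/N)$. By (5), (7) and Lemma C.1(a),
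$$W_f=\Theta(Ne^{-\alpha X_a}),\qquad W_I=Q^{-20+o(1)}e^{-\alpha X_a},\qquad x_I=Q^{-20+o(1)}x_f.\tag{8}$$
Thus $2Kx_I\le x_f$ and $\dot y_s\le x_r$, so $y_s\le-2Q+o(1)$. It follows that $y_r(\tau^*)=-Q$ whenever $\tau^*<\bar\tau$.

Define the machine's time and play by
$$\sigma(\tau)=\frac{\theta}{\ell_0}\big(X_I(\tau)-X_I(\tau_0)\big),\qquad\pi_i(\sigma(\tau))=\frac{x_i(\tau)}{x_I(\tau)}.$$
Then $S_i=\frac{\theta}{\ell_0}(X_i(\tau)-X_i(\tau_0))$. By (5) and the definition of $c_i$,
$$y_i=\ell_0Ku_i(\sigma)+(\text{a term independent of }i)+o(1)\qquad(i\in I).$$
Since $K\delta=Q$, every non-leading action has $\pi_i\le e^{-Q}$. By (8),
$$\sigma(\tau)=Q^{1+o(1)}\,\alpha\big(X_f(\tau)-X_f(\tau_0)\big).\tag{9}$$
This is at most $Q^2$, because $\alpha X_f\le y_a\le\lambda+O(1)$. So $\pi$ is a run, and Proposition 3.3 with $R=Q^2$ gives $S_{i^+}=S^*_{i^+}+O(1/Q)$. The run covers fewer than $2^{k^2}$ passes, so $S^*_{i^+}\le1$.

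Now multiply the formula for $y_r$ in (5) by $\kappa$. Using $\alpha X_b=O(k^2/N)=o(1)$, we obtain
$$\kappa y_r=\tfrac12\alpha X_f-\big(1-\tfrac34S^*_{i^+}(\sigma)\big)\lambda+O(1).\tag{10}$$

**3. NO instances.** Here $S^*_{i^+}=0$. Since $\alpha X_f\le\lambda+O(1)$, equation (10) gives $\kappa y_r\le-\lambda/3$. Hence $\tau^*=\bar\tau$, and $x_r=O(1/N)$ at all times.

Since $\alpha X_D=y_a\le\lambda+O(1)$ and $x_b+x_V=O(N^{-1/2})$, we have $\alpha X_a(\bar\tau)\ge k^2/2$. Together with (8), this gives
$$W_D(\bar\tau)\le e^{-k^2/3},\qquad\alpha X_D(\bar\tau)\le\lambda+O(1),\qquad\rho X_r(\bar\tau)=o(1).\tag{11}$$
Therefore $x_a(\bar\tau)=1-O(N^{-1/2})$, which proves part 1.

**4. YES instances: $r$ returns and $s$ does not.** On $[\tau_0,\tau^*]$, as soon as $\alpha X_f\ge1$, equation (9) gives $\sigma\ge Q^{1/2}>L2^k$, so $S^*_{i^+}=1$. Since $y_r<0$ on this interval, (10) forces $\alpha X_f\le\lambda/2+O(1)$.

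Also $y_a=\alpha X_f+o(1)$ on this interval. Thus $W_a=O(\sqrt N)$ and $x_f=1-O(N^{-1/2})$, which gives $\alpha\tau^*\le\lambda$. In particular $\tau^*<\bar\tau$, so $y_r(\tau^*)=-Q$. Applying (10) at $\tau^*$ and using the bound on $W_a$, we find
$$\alpha X_f(\tau^*)=\lambda/2+O(1),\qquad\alpha X_a(\tau^*)=o(1).\tag{12}$$

We claim that $y_s\le-Q$ until time $\bar\tau$. While this holds, we have $8\rho X_r=y_b\le\lambda+O(1)$, and $x_I\le Q^{-19}$ by Lemma C.1(a). For $\tau\ge\tau^*$, using (12) and $\kappa=\alpha/(2\rho)$,
$$\begin{aligned}y_s(\tau)-y_s(\tau_0)&\le X_r(\tau)+2\kappa KQ^{-19}\bar\tau-\kappa\big(X_f(\tau^*)-\tau_0\big)\\&\le\frac1\rho\Big(\frac\lambda8-\frac\lambda4+O(1)\Big)<0.\end{aligned}$$
So in fact $y_s\le-2Q$, and the claim follows by continuity.

**5. YES instances: $r$ takes over and yields to $b$.** Let $J=[\tau^*,\tau^*+Q^2/\rho]$ and $\psi=\rho X_r$, so that $\psi(\tau^*)=o(1)$. Since $\alpha|J|=o(1)$, we have $J\subset[0,\bar\tau]$, and on $J$
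$$W_a=O(\sqrt N),\qquad W_f=\Theta(Ne^{-\psi}),\qquad W_b=e^{8\psi}.$$
While $\psi\le\lambda/10$, we have $x_f=\Omega(N^{-1/10})$ and $x_b=O(N^{-1/5})$. Hence
$$\dot y_r\ge\rho(x_f-8x_b)-x_s-\alpha\ge\rho/N.$$
But $y_r$ starts at $-Q$ and never exceeds $2\lambda$. So $\psi$ reaches $\lambda/10$ at some time $\tau_2\le\tau^*+2NQ/\rho$. At that time the actions other than $r$ have total weight $O(N^{9/10})$, so $x_r(\tau_2)=1-O(N^{-1/10})$. Clearly $\tau_2\ge Q$.

Since $\psi\le\lambda$, there is a later time $\tau_3\in J$ with $x_r\le1/N$. At that time $U+W_a=O(N^{9/10})$. By Lemma C.1(b),
$$\tfrac{d}{d\tau}(U+W_a)\le\alpha Q^{-3}U+e^8W_rx_s,$$
and the last term is negligible. The bound on $U+W_a$ therefore persists until $\bar\tau$. Hence $x_b(\bar\tau)=1-O(N^{-1/10})$, which proves part 2. ∎

## D Details on the Hardness Results

Let $T=\lfloor\bar\tau/\eta\rfloor$, so that $p_T=x(\bar\tau)$ for the discrete rules. The matrix $B$ and the time $T$ have polynomial bit length and are computable in polynomial time. Fix $c\in(0,1/20)$ such that $N^c\le k$. Then $2^{N^c}\le Q$.

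### D.1 Stability of OMWU

We need three consequences of the standard potential argument for OMWU (Wei et al., 2021; Orabona, 2026).

**Lemma D.1.** *Run OMWU on any skew-symmetric $B\in[-1,1]^{N\times N}$, and let $p^\star\in\Delta_N$ satisfy $Bp^\star\le0$. Then:*

1. $\mathrm{KL}(p^\star,p_t)\le\log N+O(1)$ *for all $t$;*
2. $\sum_t\|p_{t+1}-p_t\|_1^2=O(\log N)$;
3. $\|p_{t'}-p^\star\|_1^2=O\big(\mathrm{KL}(p^\star,p_t)+\|B(p_t-p_{t-1})\|_\infty\big)$ *for all $t'\ge t$.*

**Proof.** Let $\hat z_t=z_t-\eta Bp_{t-1}$ and $\hat p_t=\operatorname{softmax}(\hat z_t)$, so that $\hat z_{t+1}=\hat z_t+\eta Bp_t$. Two applications of the three-point identity give
$$\begin{aligned}\eta\langle Bp_t,p^\star-p_t\rangle={}&\mathrm{KL}(p^\star,\hat p_t)-\mathrm{KL}(p^\star,\hat p_{t+1})-\mathrm{KL}(\hat p_{t+1},p_t)-\mathrm{KL}(p_t,\hat p_t)\\&+\eta\langle B(p_t-p_{t-1}),\hat p_{t+1}-p_t\rangle.\end{aligned}$$
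The left side equals $-\eta\langle p_t,Bp^\star\rangle\ge0$. By the triangle inequality and Pinsker's inequality, the last term is at most
$$\eta\big(\mathrm{KL}(p_t,\hat p_t)+\mathrm{KL}(\hat p_t,p_{t-1})+2\,\mathrm{KL}(\hat p_{t+1},p_t)\big).$$
Since $\eta\le1/4$, the potential $\Xi_t=\mathrm{KL}(p^\star,\hat p_t)+\eta\,\mathrm{KL}(\hat p_t,p_{t-1})$ satisfies
$$\Xi_{t+1}\le\Xi_t-\tfrac14\big(\mathrm{KL}(p_t,\hat p_t)+\mathrm{KL}(\hat p_{t+1},p_t)\big).\tag{13}$$

Changing the scores by $d$ in sup norm changes each log-probability by at most $2d$. Thus $\Xi_0\le\log N+O(1)$ and $\mathrm{KL}(p^\star,p_t)\le\Xi_t+O(1)$, which gives part 1. Summing (13) and applying Pinsker's inequality gives part 2.

For part 3, note that $\hat z_{t+1}-z_t=\eta B(p_t-p_{t-1})$. Hence $\Xi_{t+1}\le\mathrm{KL}(p^\star,p_t)+\|B(p_t-p_{t-1})\|_\infty$. For $t'>t$, inequality (13) bounds both $\mathrm{KL}(p^\star,\hat p_{t'})$ and $\mathrm{KL}(p_{t'},\hat p_{t'})$ by $4\Xi_{t+1}$. Pinsker's inequality finishes the proof, and also covers $t'=t$. ∎

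### D.2 Proof of Theorem 5.3

Use the game $B$ of Section 4. No action beats $a$ or $b$, so $e_a$ and $e_b$ are equilibrium strategies. Let $p^\star=e_a$ on NO instances and $p^\star=e_b$ on YES instances. Proposition 4.2 gives $\mathrm{KL}(p^\star,p_T)=O(N^{-1/10})$.

The coordinates of $p_T$ and $p_{T-1}$ differ by a factor of at most $e^{6\eta}$. So (3) gives $\|B(p_T-p_{T-1})\|_\infty=O(N^{-1/10})$. By Lemma D.1(3), $\|p_t-p^\star\|_1=O(N^{-1/20})$ for all $t\ge T$, and hence also in the limit. ∎

### D.3 Proof of Theorem 5.1, Corollary 5.2 and Theorem 5.4

**1. A nearby game with a unique and interior NE.** Let $\mu=Q^{-200}$. Pick $a',a''\in V$ and set $V'=V\setminus\{a',a''\}$. Obtain $B^1$ from $B$ by letting $a'$ beat $a$, $a''$ beat $a'$, and $a$ beat $a''$, each with payoff $\mu$. The uniform distribution $v^0$ on $V'$ satisfies $B^1v^0=0$.

Let $v=(1-\mu^5)v^0+\mu^5\mathbf 1/N$, and let $\Pi$ be the orthogonal projection onto $v^\perp$. Since $N$ is odd, we can let $\Sigma$ be the standard symplectic matrix of size $N-1$, padded with a zero row and column. Its kernel is spanned by a basis vector, which does not lie in $v^\perp$. So $\Sigma$ is nondegenerate as a form on $v^\perp$.

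The determinant of $B^1+j\mu^5\Sigma$ as a form on $v^\perp$ is therefore a nonzero polynomial in $j$ of degree $N-1$. By trying $j=1,\dots,N$, we find in polynomial time a skew-symmetric matrix $\Pi(B^1+j\mu^5\Sigma)\Pi$ whose kernel is spanned by $v$. Its entries are within $O(N\mu^5)$ of those of $B^1$. Divide it by its largest entry to obtain $B'\in[-1,1]^{N\times N}$, whose entries are within $Q^{-999}$ of those of $B^1$.

If $p\in\Delta_N$ and $B'p\le0$, then $\langle v,B'p\rangle=0$ and $v>0$ force $B'p=0$, so $p=v$. Thus $(v,v)$ is the unique NE of $B'$, and it is interior.

**2. Finite horizons.** The entries of $B'$ are within $Q^{-190}$ of those of $B$, so Proposition 4.2 applies to the dynamics on $B'$. This proves Theorem 5.4, with time $\bar\tau$ for the replicator dynamics.

By (3), it also shows that OMWU is slow on YES instances, and that its gap is $O(1/N)$ up to time $T$ on NO instances. It remains to control OMWU on NO instances after time $T$.

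**3. The actions in $D$ stay negligible.** Since $B'v=0$, we have $\langle v,z_t\rangle=0$ for all $t$. Let $Z_t=\sum_je^{z_t(j)}$. Then $Z_t\ge1$, and
$$\mathrm{KL}(v,p_t)=\log Z_t-\operatorname{ent}(v).\tag{14}$$
This is the equivalence between energy and KL divergence used by Lazarsfeld et al. (2026). With Lemma D.1(1), it gives $Z_t=O(N^2)$.

Consider $t\le Q^{500}$, and extend $x$, $X$, $U$ and the weights $W_j$ for $j\in D$ to these times. For $j\in V'$ we have $|z_t(j)|\le Q^{-400}$. The rows of $B^1$ indexed by $a,a',a''$ sum to $\alpha$ times the indicator of $D$, so
$$z_t(a)+z_t(a')+z_t(a'')=\alpha X_D(\eta t)+o(1)\ge-o(1).\tag{15}$$
Each of these three scores is at most $\log Z_t\le2\lambda+O(1)$, so each is at least $-4\lambda-O(1)$. Thus every action in $V\cup\{a\}$ has probability at least $N^{-7}$.

The rows of $B^1$ and $B$ indexed by $D$ coincide. So the errors $\epsilon_j$ for $j\in D$ still obey Definition 4.1, and the bound on $\dot U$ in Lemma C.1(b) still holds. Since $x_a\ge N^{-7}$ and $x_s=O(W_s)$,
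$$\dot U\le-\tfrac12\alpha N^{-7}U+O(U^2).$$
By (11), $U(\bar\tau)$ is negligible, so $U$ never exceeds this value afterwards. For $T\le t\le Q^{500}$, it follows that $D$ has negligible weight and probability, and that
$$\mathrm{DG}(w_t)=O(Q^{-40}),\qquad\alpha X_D(\eta t)\le\lambda+O(1),\qquad z_t(b)=o(1).\tag{16}$$

**4. The cycle dissipates the remaining energy.** By Lemma D.1(2), some $t$ with $T<t<Q^{500}$ satisfies
$$\|p_t-p_{t-1}\|_1+\|p_{t+1}-p_t\|_1\le Q^{-240}.$$
From $t$ to $t+1$, the log-probability of every action in $V\cup\{a\}$ changes by $O(Q^{-239})$. Compare the update of each of $a,a',a''$ with that of an action in $V'$. This gives $(B^1p_t)_j=O(Q^{-239})$ for $j\in\{a,a',a''\}$.

Up to a negligible term, these three quantities are $\mu$ times the pairwise differences of $p_t(a),p_t(a'),p_t(a'')$. The three probabilities therefore differ by $O(Q^{-39})$, and so they agree up to a factor $1+o(1)$. By (15) and (16), each of the three scores is at most $\lambda/3+O(1)$.

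Hence $Z_t=|V'|+O(N^{1/3})$, where $|V'|=\Theta(\sqrt N)$. By concavity, $\operatorname{ent}(v)\ge\log|V'|$. So (14) gives $\mathrm{KL}(v,p_t)=O(N^{-1/6})$. Lemma D.1(3) now yields
$$\mathrm{DG}(w_{t'})\le2\|p_{t'}-v\|_1=O(N^{-1/12})\qquad\text{for all }t'\ge t.$$
Together with Step 2 and (16), this shows that OMWU is fast on NO instances, which proves Theorem 5.1.

For large $N$, fast games have $T_\varepsilon=1$ and slow games have $T_\varepsilon>2^{N^c}$. This proves Corollary 5.2. ∎

### D.4 Proof of Theorem 5.5

Here we use the machine alone. Let $R=L2^k$, and choose a rational $\delta\le\min\{c_0R^{-4},0.01\}$ of polynomial bit length. Let $\Lambda=2^{\operatorname{poly}(N)}$ bound the slack, and put $\Gamma=\lceil(2\Lambda+4)R/\delta^2\rceil$. Take the game $B=M/2$ and the initial scores $y_0=\Gamma u^0/2$.

Set $\pi(\sigma)=p_{\lfloor\Gamma\sigma\rfloor}$. Then $u(t/\Gamma)=2y_t/\Gamma$, and each coordinate of $u$ changes by at most $2/\Gamma$ during one round. Hence
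$$\max_iu_i(\sigma)-\langle\pi(\sigma),u(\sigma)\rangle\le\frac{2\Lambda+4}{\Gamma}\le\frac{\delta^2}{R}.$$
By Markov's inequality, the non-leading mass is at most $\delta/R$ at every time. So $\pi$ is a run on $[0,R]$.

Let $\nu=(2^k-1)L+4j^+$ and $T=\Gamma\nu$. Proposition 3.3 gives $p_T(i_\nu)\ge0.99$. By Proposition 3.1, $i_\nu=i^+$ exactly on YES instances. This proves the first claim.

For fictitious play, take $\Lambda=0$ and add a lexicographically first action $s$ with $B_{is}=-B_{si}=y_0(i)+\Gamma>0$ for all $i\in I$. All scores start at zero, so $s$ is played first. This sets the machine's scores to $y_0$ plus a constant.

The largest score never decreases, because playing an action does not change its own score. It therefore stays positive, while the score of $s$ stays nonpositive. So $s$ is never played again, and the preceding argument applies with a delay of one round. Rescaling the payoffs into $[-1,1]$ does not change the play.

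Finally, fictitious play can be simulated by storing the number of times each action has been played. This takes polynomial space, so the problem is PSPACE-complete. ∎
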